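\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain} \newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark} \newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\LL}{(i\partial_t+\Delta)}

\begin{document}

\title[Generic growth for the energy-critical NLS]{Symplectic shadowing and generic growth of Sobolev norms for the energy-critical nonlinear Schr\"odinger equation on $\T^3$}
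\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the quintic nonlinear Schr\"odinger equation on the three-dimensional torus. For all but countably many $s$ in an interval $(1,s_0)$ it is proved that the solutions which stay bounded in $H^s$ form a meagre set. In the defocusing case, the generic solution is therefore global and unbounded in $H^s$. The proof combines the tri-linear Strichartz estimate with a shadowing argument from symplectic topology, which needs no information on the dynamics of the low frequencies.
\end{abstract}
\keywords{Nonlinear Schr\"odinger equation, growth of Sobolev norms, generating functions}
\subjclass[2020]{35Q55 (Primary); 37K45, 53D05 (Secondary)}
\maketitle

\section{Introduction}\label{sect:intro}
The theory of nonlinear Schr\"odinger equations on compact manifolds goes back to Bourgain \cite{B93} and to Burq--G\'erard--Tzvetkov \cite{BGT04,BGT05}. On a three-dimensional manifold $M$, solutions of
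\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u=\pm|u|^4u,\qquad u|_{t=0}=u_0\in H^s(M),
\end{equation}
conserve the $L^2$-norm and the energy $\frac12\int|\nabla u|^2\pm\frac16\int|u|^6$. The scaling symmetry on $\R^3$ leaves the energy unchanged, so the problem is energy-critical.

\medskip

Global well-posedness for small data in $H^1$ is known on $\T^3$ \cite{HTT11}, on Zoll manifolds \cite{H13}, and on $\S\times\S^2$ by the work of Herr--Strunk \cite{HS15}, who reduce it on any $M$ to a tri-linear estimate. For the defocusing sign, large data are treated in \cite{IP12} on $\T^3$ and in \cite{PTW14} on $\S^3$. These theorems propagate $H^s$-regularity for $s>1$, but they give no bound which is uniform in time. Bourgain \cite{B00} asked whether the higher Sobolev norms of a periodic solution can be unbounded.

\medskip

Growth by a large finite factor was obtained on $\T^2$ in \cite{CKSTT10} for the cubic equation and in \cite{HP15,GHP16} for higher powers. Unbounded orbits were found on $\R\times\T^2$ in \cite{HPTV15}, and a recent preprint of Chen \cite{C26} constructs infinite cascades for the cubic equation on $\T^2$. These results concern particular solutions. Hani \cite{Ha14} proposed to reach unbounded orbits by a Baire category argument and carried this out for certain truncated nonlinearities. Generic unboundedness is known for the integrable Szeg\H{o} equation \cite{GG17}. For \eqref{eq:nls} with small energy on generic irrational tori there are polynomial upper bounds \cite{D19}.

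\medskip

From now on $M=\T^3=(\R/2\pi\Z)^3$. Our result describes the typical solution.

\begin{theorem}\label{thm:main}
There are $s_0>1$ and a countable set $\Sigma$ with the following property. For $s\in(1,s_0)\setminus\Sigma$ and either sign in \eqref{eq:nls}, the set of $u_0\in H^s(\T^3)$ whose solution exists for all $t\geq0$ and is bounded in $H^s$ is meagre.
\end{theorem}

In the defocusing case all solutions are global by \cite{IP12}, so
\[
\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty
\]
holds on a dense $G_\delta$-subset of $H^s(\T^3)$. For both signs, the same is true of the generic small global solution of \cite{HTT11}. We obtain no rate of growth, $s_0$ is close to $1$, and we do not know whether $\Sigma$ is empty.

Call $u_0$ \emph{$s$-stable} if there are $\eps_0,R>0$ such that every solution with $\|u(0)-u_0\|_{H^s}\le\eps_0$ exists for $t\geq 0$ and satisfies $\|u(t)\|_{H^s}\le R$. Theorem \ref{thm:main} follows from the next statement.

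\begin{theorem}\label{thm:inst}
Let $1<s<s'<s_0$ and $s'-s\le(s-1)^2$. Then no trigonometric polynomial is both $s$-stable and $s'$-stable.
\end{theorem}

To destabilize $u_0$ we add a small wave of frequency $N$ which is concentrated at a point. It refocuses periodically. Since the equation is critical, the nonlinearity changes its profile within a time $T\sim N^{4(s-1)}$, which is a small power of $N$. For a suitable profile the $H^s$-norm grows by any prescribed factor.

The difficulty is the rest of the solution. The wave perturbs it by a negative power of $N$, and this perturbation may be amplified by $e^{CT}$. Nothing known prevents the perturbed low frequencies from producing a second wave, which interferes with the first. We do not exclude this for any given datum. Instead we compare two symplectic maps: in the first the wave and the rest evolve together, and in the second they evolve one after the other. The maps differ by a Hamiltonian which is small \emph{where their final states agree}. A variant of Hofer's energy--capacity inequality \cite{Ho90} then shows that some true orbit ends at the same point as a decoupled one, whatever it does in between. Symplectic rigidity was applied to PDEs by Kuksin \cite{K95}, and to instability in finite dimensions by Entov--Polterovich \cite{EP17}.

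Two further obstacles arise. First, the low frequencies rotate the wave with angular velocity $3\int|u|^4$, which is not conserved, and the wave acts back through this term. We compensate by placing a plane wave of the same mass in the decoupled solution. Second, balls in $H^s$ have zero symplectic capacity, so the topological argument only produces data which are close to $u_0$ in $L^2$. We recover their regularity from a boundary condition, with the help of small plane waves which record how the low frequencies act on all resonant high frequencies.

\medskip

After fixing notation, we collect the multi-linear estimates in Section \ref{sect:funct} and construct the growing wave in Section \ref{sect:growth}. Section \ref{sect:var} contains the topological lemma. In Section \ref{sect:mod} we set up the two maps, and in Section \ref{sect:reg} we recover regularity. Section \ref{sect:action} contains the estimate for the Hamiltonian and the proofs of both theorems.

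\subsection*{Notation}
We write the proof for the defocusing sign and set $F(u)=|u|^4u$ and $H(u)=\frac16\int|u|^6$. The only change for the other sign is to conjugate the solution in Lemma \ref{lem:hp}. The real derivative of $F$ is $F'(u)$, a symmetric operator.

The measure on $\T^3$ is normalized. We put $e_\xi=e^{i\xi\cdot x}$, $\|f\|=\|f\|_{L^2}$, $\langle f,g\rangle=\int f\bar g$ and $(f,g)=\Re\langle f,g\rangle$. The Fourier projection onto $S\subset\Z^3$ is $P_S$. The letters $K,B,N$ denote dyadic numbers, $P_{\le K}$ projects onto $\{|\xi|<2K\}$, $P_K=P_{\le K}-P_{\le K/2}$ for $K\geq2$, and $P_1=P_{\le1}$. A function or a set of modes \emph{has frequency $K$} if its spectrum lies in $\{K/2\le\langle\xi\rangle\le4K\}$. By $\widetilde u$ we mean $u$ or $\bar u$. A constant $C$ in an exponent is always absolute.

We use freely that \eqref{eq:nls} is locally well-posed in $H^s$ for $s>1$, on intervals depending only on the norm of the data \cite{B93}.

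\section{Function spaces and the multi-linear estimates}\label{sect:funct}
Let $I$ be a compact interval with $|I|\le2\pi$. For right-continuous $u\colon I\to L^2$ set
\[
[u]_V^2=\sup_{t_0<\dots<t_n}\sum_k\|e^{-it_{k+1}\Delta}u(t_{k+1})-e^{-it_k\Delta}u(t_k)\|^2,
\]
\[
\|u\|_V=\sup_I\|u(t)\|+[u]_V,\qquad \|f\|_{V'}=\sup_{\|g\|_V\le1}\Bigl|\int_I(f,g)\,dt\Bigr|.
\]
This is the adapted space $V^2$ of Koch--Tataru, see \cite{HHK09}. Every $P_S$ is a contraction for both norms. Testing against step functions gives $[u]_V\ls\|\LL u\|_{V'}$.

\begin{lemma}\label{lem:six}
There is $\delta\in(0,\frac1{10})$ such that the following holds. Let $u_j$ have frequency $K_j$, where $K_1\geq\dots\geq K_6$, and suppose that one $u_j$ has at most $\theta K_j^3$ Fourier modes. Then $\bigl|\int_I\int\prod_j\widetilde u_j\bigr|$ vanishes unless $K_2\sim K_1$, and it is bounded by a constant times
\[
K_1^{-2}\min\Bigl\{\Bigl(\theta\frac{K_6}{K_1}\Bigr)^{4\delta}+K_3^{-4\delta},\ |I|K_3^2\Bigr\}\prod_{j=1}^6K_j\|u_j\|_V.
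\]
\end{lemma}
\begin{proof}
The second bound follows from Bernstein's inequality. The tri-linear estimate \cite[Proposition~3.3]{HS15}, which holds on $\T^3$ by \cite[Proposition~3.5]{HTT11}, states that
\[
\|u_1u_3u_6\|_{L^2(I\times\T^3)}\ls\Bigl(\frac{K_6}{K_1}+\frac1{K_3}\Bigr)^{\delta_0}K_3K_6\|u_1\|_V\|u_3\|_V\|u_6\|_V
\]
for some $\delta_0>0$. Applying it also to $u_2u_4u_5$, we get the claim with $(K_6/K_1+1/K_3)^{\delta_0}$ in place of the minimum.

By \cite{B93} we have $\|u_j\|_{L^p}\ls K_j^{3/2-5/p}\|u_j\|_V$ for $p=5,6$. For the factor with few modes, interpolation between $L^5$ and $L^\infty$ gains $\theta^{1/12}$ in $L^6$. H\"older's inequality thus gives the claim with $\theta^{1/12}(K_1/K_6)^{4/3}$ in place of the minimum. It remains to take a weighted geometric mean.
\end{proof}

Throughout, $s_0=1+\eta$, where $\eta\le\delta^2/200$ will be fixed in Section \ref{sect:mod}. An \emph{envelope} is a nonincreasing sequence $0<a_K\le1$ such that $K^\eta a_K$ is nondecreasing. We set
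\[
\|u\|_a=\sup_K\frac{K}{a_K}\|P_Ku\|_V,\qquad \|f\|_a'=\sup_K\frac K{a_K}\|P_Kf\|_{V'}.
\]
For functions of $x$ alone, $\|\cdot\|_a$ is defined with the $L^2$-norm in place of $V$. For $a_K=K^{1-s}$ we write $\|u\|_{(s)}$.

\begin{lemma}\label{lem:five}
We have $\|\widetilde u_1\cdots\widetilde u_5\|_a'\ls\inf_K(|I|K^3+a_K)\prod_j\|u_j\|_a$.
\end{lemma}
\begin{proof}
Normalize $\|u_j\|_a=1$, test with a function of frequency $K_0$, and apply Lemma \ref{lem:six}. One of the five factors has frequency $\sim K_1\geq K_0$ and contributes at most $Ca_{K_0}$. For fixed $K_1$, the sum of $(K_6/K_1)^{4\delta}+K_3^{-4\delta}$ over the other frequencies is bounded. If $K_3>K$, a second factor contributes at most $a_K$. The terms with $K_3\le K$ give $|I|K^3$ by the second bound. Finally, $\sum_{K_1\geq K_0}K_0K_1^{-2}\ls K_0^{-1}$.
\end{proof}

Consequently, for finite $S$ and $0\le\lambda\le1$, solutions of $\LL u=\lambda P_SF(u)$ satisfy $\|u\|_a\le2\|u(t_0)\|_a$, $t_0\in I$, as soon as the infimum is small in terms of $\|u(t_0)\|_a$, or $\|u(t_0)\|_a$ is small.

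\medskip

Next we describe how low frequencies act on high ones. For $B\geq2$, join $\xi,\xi'\in\Z^3$ by an edge if $|\xi-\xi'|\le8B$ and $\bigl||\xi|^2-|\xi'|^2\bigr|\le B^{20}$. The connected components are called \emph{$B$-clusters}. By a lemma of Bourgain \cite{B99}, see also \cite[Proposition~2.5]{BM19}, each of them has diameter at most $B^C$. For a function $w$ we denote by $w^\sharp$ the operator $\sum_\sC P_\sC wP_\sC$, summed over all $B$-clusters.

\begin{lemma}\label{lem:osc}
Let $w=\widetilde\ell_1\cdots\widetilde\ell_4$, where the $\ell_j$ have spectrum in $\{|\xi|<2B\}$. If $f,g$ have spectrum in $\{|\xi|\geq B^{10}\}$, then
\[
\Bigl|\int_I\langle(w-w^\sharp)f,g\rangle dt\Bigr|+\Bigl|\int_I\int wfg\Bigr|\ls B^{-1}\|f\|_V\|g\|_V\prod_j\|\ell_j\|_V.
\]
\end{lemma}
\begin{proof}
We have $\langle(w-w^\sharp)f,g\rangle=\sum_{|\nu|<8B}\widehat w(\nu)\langle e_\nu P_{S_\nu}f,g\rangle$, where $S_\nu$ consists of those $\xi$ for which $\xi$ and $\xi+\nu$ lie in different clusters. On $S_\nu$ we have $\bigl||\xi+\nu|^2-|\xi|^2\bigr|>B^{20}$. Extend the six functions by zero. Split each smoothly into a part whose space-time spectrum lies within $B^{20}/100$ of the paraboloid, and a remainder. The six first parts contribute zero. Both parts are bounded in $L^2_tL^2_x\cap L^\infty_tL^2_x$ by the $V$-norm, and the remainder gains $B^{-10}$ in $L^2_tL^2_x$, see \cite[Corollary~2.18]{HHK09}. Bernstein's inequality for the $\ell_j$ costs $B^6$, and the sum over $\nu$ costs $B^3$. The second integral is treated in the same way, because $|\xi|^2+|\xi'|^2\geq2B^{20}$ on the spectra of $f$ and $g$.
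\end{proof}

We define the self-adjoint operator
\[
\sW^B[v]=\bigl(3|P_{\le B}v|^4\bigr)^\sharp.
\]
On a cluster consisting of one point it acts as the real number $3\int|P_{\le B}v|^4$.

\begin{lemma}\label{lem:para}
Let $\|v\|_a\ls1$ and $K\geq B^{20}$. Let $S$ be a union of $B$-clusters of frequency $K$ with $\#S\le\theta K^3$. Then, for an absolute dyadic constant $C_0$,
\begin{equation}\label{eq:para}
\|P_S(F(v)-\sW^B[v]v)\|_{V'}\ls(\theta^\delta a_K^4+B^{-\delta})\sup_{K'\geq K/C_0}\|P_{K'}v\|_V.
\end{equation}
If $f$ has spectrum in $S$ and $2\le B'\le B$, then
\begin{equation}\label{eq:coarse}
\|(\sW^B[v]-\sW^{B'}[v])f\|_{V'}\ls (B')^{-\delta}\|f\|_V.
\end{equation}
\end{lemma}
\begin{proof}
Write $v=\ell+v_1$ with $\ell=P_{\le B}v$. We have $P_SF(\ell)=0$. The terms linear in $v_1$ are $3|\ell|^4v_1+2|\ell|^2\ell^2\bar v_1$, and Lemma \ref{lem:osc} applies to them. In all other terms $K_3>B$, and we use Lemma \ref{lem:six}. We keep the $V$-norm of a factor of frequency $\sim K_1\geq K$. The envelopes of the other four factors are bounded by $1$ and also by $a_{K_6}^4\ls a_K^4(K_1/K_6)^{4\eta}$. Summation gives \eqref{eq:para}.

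For \eqref{eq:coarse}, note that $B'$-clusters are contained in $B$-clusters, so that we may test against functions with spectrum in $S$. Lemma \ref{lem:osc} removes both signs $\sharp$. The remaining terms have $B'<K_3\le B$, and Lemma \ref{lem:six} applies.
\end{proof}

By \eqref{eq:coarse} and Bernstein's inequality,
\begin{equation}\label{eq:small}
\|\sW^B[v]f\|_{V'}\ls\inf_{B'\le B}\bigl((B')^{-\delta}+|I|(B')^2\bigr)\|f\|_V.
\end{equation}
This factor is small if $|I|$ is small and $B$ is large. Suppose now that $[0,T]$ is divided into such intervals, with $\|v\|_a\ls1$ on each. Let $w$ have spectrum in $S$ and solve $(i\partial_t+\Delta-\kappa\sW^B[v])w=f$, where $\kappa\in[0,1]$ is constant on each interval. Denote by $\sU(t)$ the unitary propagator for $f=0$. By \eqref{eq:small}, and by pairing with homogeneous solutions,
\begin{equation}\label{eq:duh}
\begin{gathered}
\|w\|_{V(I)}\ls\|w(\min I)\|+\|f\|_{V'(I)},\\
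\|w(t)-\sU(t)w(0)\|\ls\sum_I\|f\|_{V'(I)}.
\end{gathered}
\end{equation}

\section{Growth for concentrated waves}\label{sect:growth}
Our starting point is the resonant system on $\Z^2$,
\begin{equation}\label{eq:res}
i\partial_\tau A_k=\sum A_{k_1}\bar A_{k_2}A_{k_3}\bar A_{k_4}A_{k_5},
\end{equation}
where the sum is over $\sum_j(-1)^{j+1}k_j=k$ and $\sum_j(-1)^{j+1}|k_j|^2=|k|^2$. The following result is due to Haus--Procesi, who adapt the construction of \cite{CKSTT10}.

\begin{lemma}[{\cite{HP15}, see also \cite[Section~2]{GHP16}}]\label{lem:hp}
For all $s>1$ and $L>1$ there are $\tau_1>0$ and a solution of \eqref{eq:res}, supported in a fixed finite set, such that
\[
\sum_k|k|^{2s}|A_k(\tau_1)|^2\geq L\sum_k|k|^{2s}|A_k(0)|^2>0.
\]
\end{lemma}

Periodic solutions built directly from finitely many modes would be far too slow for our purpose. We therefore embed \eqref{eq:res} into the continuous resonant equation of \cite{FGH16,BGHS18},
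\begin{equation}\label{eq:cr}
i\partial_\tau g=\sT_\infty g,\qquad \sT_\infty g=\int_\R e^{-i\sigma\Delta}F(e^{i\sigma\Delta}g)\,d\sigma\quad\text{on }\R^3.
\end{equation}
By the Strichartz estimates, $\sT_\infty$ is continuous on $\dot H^1(\R^3)$. We use the conventions $g=\int\widehat g(\xi)e^{ix\cdot\xi}d\xi$ and $\|g\|_{\dot H^s}=\||\xi|^s\widehat g\|_{L^2}$.

\begin{lemma}\label{lem:cr}
For all $1<s<2$ and $L>1$ there is a solution $g\in C^1([0,\tau_0],H^1(\R^3))$ of \eqref{eq:cr} such that $\widehat{g(0)}\in C_c^\infty(\R^3\setminus\{0\})$ and $\|g(\tau_0)\|_{\dot H^s}>L\|g(0)\|_{\dot H^s}$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Write $x=(x',x_3)$ and $\|f\|_{\mathcal A}=\int\|\widehat f(\xi',\cdot)\|_{L^2(\R)}d\xi'$. The one-dimensional $L^6$ Strichartz estimate shows that $e^{i\sigma\Delta}$ maps $\mathcal A$ to $L^6_{\sigma,x_3}L^\infty_{x'}$ and $L^2$ to $L^6_{\sigma,x_3}L^2_{x'}$. Hence the five-linear map behind $\sT_\infty$ is bounded from $\mathcal A^4\times L^2$ to $L^2$. Fixing the five frequencies $\xi_j'$, we see that it is also bounded from $\mathcal A^5$ to $\mathcal A$. Thus $\sT_\infty$ is Lipschitz on bounded sets for the norm
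\[
\|f\|_\beta=\|f\|_{\mathcal A}+\beta\|f\|_{L^2},
\]
uniformly in $\beta>0$. Moreover, $H^1$-regularity persists as long as the $\mathcal A$-norm is bounded.

\emph{Step 2.} Let $G(x_3)=e^{-x_3^2}$ and
\[
\Gamma(\lambda)=\int_\R e^{i\lambda\sigma}e^{-i\sigma\partial^2}F(e^{i\sigma\partial^2}G)\,d\sigma\in L^2(\R).
\]
The integrand is $O(\langle\sigma\rangle^{-2})$ in $L^2$, so $\Gamma$ is continuous and tends to zero as $|\lambda|\to\infty$. Gaussians maximize the one-dimensional $L^6$ Strichartz inequality \cite{F07}, and the Euler--Lagrange equation reads $\Gamma(0)=c_GG$ with $c_G>0$.

Take $A$ from Lemma \ref{lem:hp} and $b\in C_c^\infty(\R^2,[0,1])$ with $b=1$ on the unit disc. Put $b_k(\tau,\cdot)=bA_k(c_Gb^4\tau)$, $\tau_0=\tau_1/c_G$, $f_\alpha=\alpha^{1/2}f(\alpha\,\cdot)$, and
\[
g^{\rm app}(\tau,x)=\sum_kb_k(\tau,\beta x')e^{ik\cdot x'}G_\alpha(x_3).
\]
Then $\|g^{\rm app}\|_\beta\ls1$ on $[0,\tau_0]$, uniformly in $\alpha,\beta\le1$. We compute
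\[
\sT_\infty g^{\rm app}=\sum_{k_1,\dots,k_5}\int e^{i\xi'\cdot x'}\,\Gamma\Bigl(\frac{\omega}{\alpha^2}\Bigr)_{\!\alpha}(x_3)\;\widehat b_{k_1}(\zeta_1)\overline{\widehat b_{k_2}(\zeta_2)}\cdots\widehat b_{k_5}(\zeta_5)\,d\zeta,
\]
where $\xi_j'=k_j+\beta\zeta_j$, $\xi'=\sum(-1)^{j+1}\xi_j'$ and $\omega=|\xi'|^2-\sum(-1)^{j+1}|\xi'_j|^2$. As $\beta\to0$, dominated convergence allows us to replace $\omega$ by its value at $\zeta=0$, with an error tending to zero in $\|\cdot\|_\beta$. If we then let $\alpha\to0$, the terms with $\omega\neq0$ disappear. The other terms add up to $i\partial_\tau g^{\rm app}$, by \eqref{eq:res}.

\emph{Step 3.} Choose $g(0)$ with Fourier transform in $C_c^\infty(\R^3\setminus\{0\})$, close to $g^{\rm app}(0)$ in $\mathcal A\cap H^2$. By Gronwall's inequality $g$ exists on $[0,\tau_0]$, and $\|g-g^{\rm app}\|_\beta$ is as small as we please. The Fourier transform of $g^{\rm app}$ concentrates at the points $(k,0)$. Hence, up to a common constant and arbitrarily small errors, $\beta^2\|g(0)\|_{\dot H^s}^2$ equals $\int b^2\cdot\sum|k|^{2s}|A_k(0)|^2$, while $\beta^2\|g(\tau_0)\|^2_{\dot H^s}$ is at least $|\{b=1\}|\sum|k|^{2s}|A_k(\tau_1)|^2$.
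\end{proof}

We return to the torus. If $\widehat g$ is continuous and compactly supported, let
\[
T_Ng=N^{-5/2}\sum_\xi\widehat g(\xi/N)e_\xi.
\]
This is the periodization of $N^{1/2}g(Nx)$, and $N^{1-s}\|T_Ng\|_{H^s}\to\|g\|_{\dot H^s}$. Further, let $\sT f=\int_0^{2\pi}e^{-it\Delta}F(e^{it\Delta}f)\,dt$. The next lemma is a limit of the type studied in \cite{BGHS18}.

\begin{lemma}\label{lem:limit}
There is $\mathfrak S\in[1,\infty)$ such that
\[
\|\sT(T_Ng)-\mathfrak S\,T_N\sT_\infty g\|_{H^1}\to0\qquad(N\to\infty)
\]
for $\widehat g\in C_c^\infty(\R^3)$, uniformly on bounded subsets of finite-dimensional spaces.
\end{lemma}
\begin{proof}
Since $\|F(e^{i\sigma\Delta}g)\|_{L^1}\ls\langle\sigma\rangle^{-9/2}$, the integral defining $\widehat{\sT_\infty g}$ converges uniformly. Let $U=e^{it\Delta}T_Ng$ and fix a large $Q$. Consider the arcs $|t-2\pi a/q|\le QN^{-2}$ with $(a,q)=1$ and $q\le Q$.

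Off the arcs, Weyl's inequality \cite[Lemma~3.18]{B93} gives $\|U(t)\|_{L^\infty}\ls Q^{-3/2}N^{1/2}$. Together with the $L^5$ Strichartz estimate, this yields $\iint|U|^6\ls Q^{-3/2}N^{-2}$ there. By duality and the $L^6$ estimate, these times contribute $O(Q^{-5/4})$ in $H^1$.

On an arc, write $t=2\pi a/q+\sigma N^{-2}$. The operator $J=e^{2\pi i(a/q)\Delta}$ is a combination of translations by points of $\frac{2\pi}q\Z^3$. Its coefficients are Gauss sums, and the nonzero ones have the same modulus $c_q\le(2/q)^{3/2}$. The translates of $T_Ne^{i\sigma\Delta}g$ are disjointly supported up to rapidly decaying errors. Hence
\[
F(U(t))=c_q^4N^2JT_NF(e^{i\sigma\Delta}g)+O(N^{-\infty}),
\]
and the arc contributes $c_q^4T_N\int_{-Q}^Qe^{-i\sigma\Delta}F(e^{i\sigma\Delta}g)\,d\sigma+o(1)$. We let $Q\to\infty$ and put $\mathfrak S=\sum_q\sum_{(a,q)=1}c_q^4$, with $a$ taken modulo $q$.
\end{proof}

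\begin{prop}\label{prop:wave}
Let $1<s<2$ and $\eps_0,L>0$. There are $\tau_0>0$ and $g_0$, with $\widehat g_0\in C_c^\infty(\R^3\setminus\{0\})$ and $\|g_0\|_{\dot H^s}=\eps_0/2$, such that the following holds. Put
\[
\eps=N^{1-s},\qquad T=2\pi\lfloor\tau_0\eps^{-4}\rfloor.
\]
Let $\sG=\sG_N\subset\Z^3$ be finite sets which, for each $C$, miss only $o(N^3)$ points of the ball $\{|\xi|\le CN\}$, and let $\Pi=P_\sG$. If $v=\Pi v$ solves $\LL v=\Pi F(v)$ and $\|v(0)-\eps T_Ng_0\|_{H^1}=o(\eps)$, then $\|v(T)\|_{H^s}\geq L$ for large $N$.
\end{prop}
\begin{proof}
After rescaling time and amplitude, Lemma \ref{lem:cr} gives a solution of $i\partial_\tau g=\mathfrak S\sT_\infty g$ with $\|g(0)\|_{\dot H^s}=\eps_0/2$ and $\|g(\tau_0)\|_{\dot H^s}>L$. Let $g_0=g(0)$.

By conservation of energy, $x_n=\eps^{-1}v(2\pi n)$ is bounded in $H^1$. By Lemma \ref{lem:five}, the map $\sT$ is Lipschitz on bounded sets for the norm $\|\cdot\|_{(1)}$, and in this norm
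\[
x_{n+1}=x_n-i\eps^4\Pi\sT x_n+O(\eps^8).
\]
Approximate $g$ in $C^1([0,\tau_0],H^1)$ by a smooth curve $\check g$ in a finite-dimensional space of functions with Fourier transform in $C_c^\infty$. By Lemma \ref{lem:limit} and the assumption on $\sG$, the sequence $T_N\check g(n\eps^4)$ satisfies the same recursion up to an arbitrarily small multiple of $\eps^4$. By the discrete Gronwall inequality, $\eps^{-1}v(T)-T_N\check g(\tau_0)$ is arbitrarily small in $\|\cdot\|_{(1)}$. We conclude by restricting to an annulus $N/C\le|\xi|\le CN$ with $C$ large.
\end{proof}

\section{A variational lemma}\label{sect:var}
Let $E$ be a complex Hilbert space of finite dimension. Let $\chi_p$, $0\le p\le P$, be a family of diffeomorphisms with $\chi_0=\mathrm{id}$ and
\[
i\partial_p\chi_p=\nabla G_p\circ\chi_p,
\]
where $G$ is real-valued, smooth on $E$ and piecewise smooth in $p$. Fix $z_0\in E$ and $r>0$. We call $z$ an \emph{eigenpoint} of $\chi_p$ if
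\[
\|z-z_0\|\le r,\qquad \chi_p(z)-z_0=\omega(z-z_0),\qquad\omega=\frac{2i-\nu}{2i+\nu},
\]
for some $\nu\in[1,2]$. Note that $|\omega|=1$ and $|\omega-1|\geq\frac12$. The following lemma is close to Hofer's theorem on leafwise intersections \cite{Ho90}. The point is that $G_p$ has to be small only at eigenpoints, and that the constant does not depend on $\dim E$.

\begin{lemma}\label{lem:var}
Let $h>0$ and $Ph\le r^2/100$. Suppose that $|G_p(\chi_p(z))|\le h$ whenever $z$ is an eigenpoint of $\chi_p$, $0\le p\le P$. Then $\chi_P$ has an eigenpoint.
\end{lemma}
\begin{proof}
\emph{Step 1.} We may assume that $z_0=0$ and, after a cut-off far from the trajectories of the ball, that $G$ has compact support. The points
\begin{equation}\label{eq:graph}
\Bigl(\frac{z+Z}2,\ i(Z-z)\Bigr),\qquad Z=\chi_p(z),
\end{equation}
form a Lagrangian submanifold of $T^*E$, which is obtained from the zero section by a compactly supported Hamiltonian isotopy. The construction of Chaperon and Sikorav \cite{Ch84,S87}, see also \cite{V92}, provides functions $S_p(x,\zeta)$ on $E\times\R^k$, continuous and piecewise smooth in $p$, with these properties:
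\begin{itemize}
\item $S_0$ is a nondegenerate quadratic form in $\zeta$, and the first derivatives of $S_p-S_0$ in $p,x,\zeta$ are bounded;
\item the pairs $(x,\nabla_xS_p)$ with $\nabla_\zeta S_p=0$ are exactly the points \eqref{eq:graph};
\item at these points the Hamilton--Jacobi equation $\partial_pS_p=G_p(Z)$ holds.
\end{itemize}

\emph{Step 2.} Let $\nu\colon\R\to[1,2]$ be smooth, nondecreasing and constant near $\pm\infty$, with $\nu'=\frac12$ on $[0,1]$. Let $g$ be a smooth function with $g'=1$ near $\pm\infty$ and $g'\geq-r^2/8$, whose only critical points are a nondegenerate maximum at $0$ and a nondegenerate minimum at $1$, with $g(0)-g(1)=r^2/16$. Put
\[
\sF_p(y,x,\zeta)=S_p(x,\zeta)+\tfrac12\nu(y)\|x\|^2+g(y).
\]
The gradient of $\sF_p$ is bounded away from zero outside a compact set. At a critical point we have $\frac12\nu'\|x\|^2=-g'$, so $y\in[0,1]$ and $\|x\|^2\le r^2/2$. Also $i(Z-z)=-\nu x$, so $Z=\omega z$ and $\|z\|^2=(1+\nu^2/4)\|x\|^2\le r^2$. Thus every critical point comes from an eigenpoint, and $|\partial_p\sF_p|\le2h$ on a neighbourhood of the critical set.

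Let $\psi$ be a cut-off which vanishes near the critical set and equals $1$ outside this neighbourhood. The vector field $-\psi\,\partial_p\sF_p\,\nabla\sF_p/|\nabla\sF_p|^2$ is bounded, and along its flow $\sF_p$ changes at the rate $(1-\psi)\partial_p\sF_p$. We obtain a diffeomorphism $\varsigma$ with
\[
|\sF_P\circ\varsigma-\sF_0|\le\kappa:=r^2/50.
\]

\emph{Step 3.} The function $\sF_0$ has exactly two critical points. Both are nondegenerate, and their values are $g(1)$ and $g(1)+r^2/16$. Let $a=g(1)-\frac52\kappa$ and $b=g(1)+\frac12\kappa$. Denoting sublevel sets by superscripts, the map
\[
H_*(\sF_0^{b},\sF_0^{a})\to H_*(\sF_0^{b+2\kappa},\sF_0^{a+2\kappa})
\]
is an isomorphism of nonzero groups. It factors through $H_*(\sF_P^{b+\kappa},\sF_P^{a+\kappa})$, which would vanish if $\sF_P$ had no critical point.
\end{proof}

\section{The modified flow}\label{sect:mod}
Assume, contrary to Theorem \ref{thm:inst}, that a trigonometric polynomial $u_0$ is both $s$-stable and $s'$-stable, with constants $\eps_0$ and $R$. Let $g_0,\tau_0,\eps,T$ be as in Proposition \ref{prop:wave} with $L=R+2$.

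We fix $R_1$ large in terms of $R$, and then a small $\tau_*\in 2\pi/\mathbb N$. The intervals $[j\tau_*,(j+1)\tau_*]\subset[0,T]$ are called \emph{steps}. Next $N$ is taken large, and finally a Galerkin cut-off $\Lambda$ is taken large in terms of $N$. Implicit constants never depend on $N$ or $\Lambda$. Whenever we use the smallness of $\tau_*$, the constants to be absorbed do not depend on $\tau_*$.

Let $c>0$ be a small absolute constant and assume $\eta\le\delta c^2/20$. With
\[
\gamma=s'-s,\qquad\rho=N^{\gamma/(2s'-2)},
\]
we use the following increasing list of scales, rounded to dyadic numbers:
\[
B_0=N^{c^2},\quad B=N^c,\quad N_0=N^{1/2},\quad N_-=\frac N\rho,\quad N_*=N^{1-2\gamma},\quad N_+=N\rho^{\delta/5}.
\]
We choose $c$ so that $B_0^C\le B^{\delta/10}$ and $B^C\le N^{1/10}$ for all absolute constants $C$ occurring below. The radius is $r=\eps N_+^{-1}\rho^{-4\eta}$. Since $\gamma\le(s-1)^2$ and $N^\gamma\le\rho^{2\eta}$, we have
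\begin{equation}\label{eq:scales}
\rho\le\eps^{-1},\quad \frac N{N_*}\ls\rho^{4\eta},\quad N_-^{1-s'}=o(\eps),\quad rN_+^{s'}=o(1),\quad B_0^{-\delta}\ls\eps^{20}.
\end{equation}

From now on, a \emph{cluster} is a $B$-cluster and $\sW=\sW^B$. For $K>N^{1/4}$ we redefine $P_{\le K}$ as the projection onto the union of all clusters which meet $\{|\xi|<2K\}$. Then $P_K$ still has frequency $K$, and for $K\geq N_0$ its spectrum is a union of clusters. The phase space is $E=P_{\le\Lambda}L^2$.

Let $\sG$ consist of those points in the spectrum of $P_{\le N_+}-P_{\le N_-}$ which form a cluster by themselves, and let $\Pi=P_\sG$. Any other point satisfies $|2\xi\cdot\nu+|\nu|^2|\le B^{20}$ for some $0<|\nu|\le8B$. Hence, for $N_-<K\le N_+$,
\begin{equation}\label{eq:thin}
\operatorname{rank}\bigl((1-\Pi)P_K\bigr)\ls B^{23}K^2\le N^{-1/2}K^3,
\end{equation}
and $\sG$ satisfies the assumption of Proposition \ref{prop:wave}.

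\medskip

The next lemma says that the action of the low frequencies on all high frequencies is determined by its action on a few plane waves.

\begin{lemma}\label{lem:probe}
There is a set $\sP_0$ of at most $B_0^C$ points in the spectrum of $P_{N_0}$, lying in different clusters, with the following property. Let $\|v\|_{(s)},\|v'\|_{(s)}\ls1$ on each step, and let $\sU,\sU'$ be the corresponding propagators at time $T$ in \eqref{eq:duh}, with the same $\kappa$. Then
\[
\|(\sU-\sU')P_{>N_+}\|_{L^2\to L^2}\ls TB_0^{-\delta}+B_0^C\max_{\xi\in\sP_0}\|(\sU-\sU')e_\xi\|.
\]
\end{lemma}
\begin{proof}
Call two sets $\sC$ and $\sC+\zeta$ \emph{congruent} if $\zeta\in\Z^3$ is orthogonal to $\sC-\sC$. Then $|\xi+\zeta|^2-|\xi|^2$ is a constant integer on $\sC$. Since $T\in2\pi\Z$, multiplication by $e_\zeta$ intertwines the restrictions of $\sU$ to congruent clusters. The same holds for $B_0$-clusters and the propagator $\sU_0$ defined with $\sW^{B_0}$.

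\emph{Step 1.} Let $\sC\ni\xi$ be a $B_0$-cluster with $|\xi|>N_+$, and let $\Gamma$ be the real span of $\sC-\sC$. It has a basis of integer vectors $\nu$ with $|\nu|\le8B_0$ and $|\xi\cdot\nu|\le B_0^C$. Hence the orthogonal projection $\xi_\Gamma$ has length at most $B_0^C$, so $\Gamma\neq\R^3$, and there are at most $B_0^C$ possible pairs $(\Gamma,\xi_\Gamma)$. The pair determines the edges within $\xi+\Gamma$, and thus the congruence class of $\sC$.

\emph{Step 2.} Fix one $\sC$ for each pair. The affine lattice $\xi+(\Gamma^\perp\cap\Z^3)$ has rank $k\geq1$. It contains at least $B_0^{-C}N_0^k$ points $\xi'$ with $\frac54N_0\le|\xi'|\le\frac74N_0$. Discard those for which $|\xi'\cdot\nu|\le B^C$ for some integer vector $\nu\notin\Gamma$ with $|\nu|\le8B$. This removes at most $B^{C'}N_0^{k-1}$ points.

If $C$ is large, the cluster of each remaining $\xi'$ is contained in $\xi'+\Gamma$. So these clusters are congruent to each other, and the $B_0$-cluster of $\xi'$ is a copy of $\sC$. Choose $\#\sC$ such copies, in clusters which have not been used before. Put the $i$-th point of the $i$-th copy into $\sP_0$. For the first copy $\sC_1$ we obtain
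\[
\|(\sU-\sU')P_{\sC_1}\|_{L^2\to L^2}\le\#\sC\,\max_{\xi\in\sP_0}\|(\sU-\sU')e_\xi\|.
\]

\emph{Step 3.} By \eqref{eq:coarse} and \eqref{eq:duh}, the operators $\sU-\sU_0$ and $\sU'-\sU_0'$ have norm $O(TB_0^{-\delta})$ on the range of $P_K$ for every $K\geq N_0$. This gives the asserted bound for $\sU_0-\sU_0'$ on $\sC_1$, and then on every congruent $B_0$-cluster. Since $\sU_0-\sU_0'$ is block diagonal with respect to $B_0$-clusters, the lemma follows.
\end{proof}

We need a flow which is under control on a whole $L^2$-ball. Let $\sP$ be the union of the clusters which meet $\sP_0$. The \emph{blocks} are the spectra of the $P_K$, $K\le\Lambda$, except that for $K=N_0$ we split the spectrum into $\sP$ and the rest. For a block $b$ of frequency $K_b$, write $u_b=P_bu$. Let $\psi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with values in $[0,1]$. We set
\[
\pi u=\sum_b\pi_bu,\qquad\pi_bu=\psi\bigl(K_b^s\|u_b\|/R_1\bigr)u_b,\qquad u^+=P_{>N_+}u,
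\]
\[
\widetilde H(u)=H(\pi u)+\tfrac12(\sW u^+,u^+)-\tfrac12(\sW\pi u^+,\pi u^+),\qquad\sW=\sW[\pi u].
\]
The function $\widetilde H$ is smooth and invariant under $u\mapsto e^{i\vartheta}u$. It coincides with $H$ where $K_b^s\|u_b\|\le R_1$ for all $b$. If $\pi_b'$ denotes the real derivative of $\pi_b$, which is symmetric, then
\begin{equation}\label{eq:grad}
P_b\nabla\widetilde H(u)=\begin{cases}
\sW u_b+\pi_b'(u)P_b\bigl(F(\pi u)-\sW\pi u\bigr),&K_b>N_+,\\
\pi_b'(u)P_b\bigl(F(\pi u)+F_0\bigr),&K_b\le N_+.
\end{cases}
\end{equation}
The term $F_0$ comes from differentiating $\sW$. It has spectrum in $\{|\xi|<2B\}$, and $\|F_0\|\ls B^6\|u^+\|^2$.

Let $P=T/\tau_*$. For $p=j+\lambda\in[0,P]$ with $0\le\lambda\le1$, let $\kappa_p(t)$ be equal to $1$ for $t<j\tau_*$, to $\lambda$ on the next step, and to $0$ afterwards. We consider the equations
\begin{align}
\LL u&=\kappa_p\nabla\widetilde H(u),\label{eq:mod}\\
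\LL u&=\kappa_pP_{\le\Lambda}F(u),\label{eq:gal}\\
\LL v&=\kappa_p\Pi F(\Pi v)\label{eq:pi}
\end{align}
on $E$. All three conserve the $L^2$-norm.

\begin{lemma}\label{lem:apriori}
Let $u$ solve \eqref{eq:mod} with $\|u^+(0)\|\le r$. Then on each step $\|\pi u\|_{(s)}\ls1$ and $\|\pi_bu\|_V\ls\|u_b\|_V$, and $\pi_b'(u)$ is uniformly bounded on $V$ and $V'$.
\end{lemma}
\begin{proof}
By \eqref{eq:grad}, the derivative of $\|u_b\|$ vanishes whenever $\|u_b\|\geq2R_1K_b^{-s}$. So for each block there are two possibilities. Either $\pi_bu$ and $\pi_b'(u)$ vanish for all times and $\|u_b\|$ is constant, or $\|u_b\|\le2R_1K_b^{-s}$ for all times. In particular $\|u^+\|\ls N^{-1}$, and $\|F_0\|\le N^{-1}$.

Let $Y$ be the maximum of $K_b^s[u_b]_V$ over the blocks of the second kind, taken on an initial part of a step. The map $\pi_b$ commutes with $e^{it\Delta}$. Its Lipschitz constant is $O(1)$, and that of $\pi'_b$ is $O(K_b^s)$. Hence all assertions hold as long as $Y\le1$. In that case \eqref{eq:grad}, Lemma \ref{lem:five} and \eqref{eq:small} give $Y\le\frac12$, provided that $\tau_*$ is small and $N$ is large. The lemma follows by continuity.
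\end{proof}

We can now define the isotopy. Let $\Phi_p$ and $\Psi_p$ be the time-$T$ maps of \eqref{eq:mod} and \eqref{eq:pi}. Since $e^{iT\Delta}=\mathrm{id}$, both are the identity for $p=0$, and $\Psi_p$ does not change the modes outside $\sG$. Let
\[
\varphi=\eps\Pi T_Ng_0,\qquad m=\|\varphi\|\sim N^{-s},
\]
and let $e_*=e_{\xi_*}$ for some $\xi_*\in\sG$ in the spectrum of $P_{N_*}$. Let $\sR_\alpha$ be the unitary rotation by the angle $\alpha$ in the complex span of the orthonormal vectors $e_*$ and $\varphi/m$, so that $\sR=\sR_{\pi/2}$ maps $me_*$ to $\varphi$. We put
\[
z_0=u_0+me_*+\mu\sum_{\xi\in\sP_0}e_\xi,\qquad\mu=N_0^{-s}B^{-\delta/2},
\]
\[
\chi_p=\Phi_p^{-1}\Psi_p\sR^{-1}\Psi_p^{-1}\Phi_p\sR.
\]

Let $z$ be an eigenpoint of $\chi_p$ and $z'=\chi_p(z)$. We denote by $u$ and $u'$ the solutions of \eqref{eq:mod} with data $\sR z$ and $z'$, and by $y$ and $y'$ their values at time $T$. Thus $u$ carries the wave $\varphi$, while $u'$ carries the plane wave $me_*$. By the definition of $\chi_p$,
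\begin{equation}\label{eq:bc}
y=\Psi_p\sR\Psi_p^{-1}y',\qquad\text{and in particular}\qquad(1-\Pi)y=(1-\Pi)y'.
\end{equation}

\section{Regularity of the eigenpoints}\label{sect:reg}
In this section we show that the modifications are not active at an eigenpoint. This is the only place where the stability of $u_0$ is used.

\begin{prop}\label{prop:reg}
Let $N$ be large, and let $\Lambda$ be large in terms of $N$. For every $p$ and every eigenpoint of $\chi_p$, the functions $u$ and $u'$ solve \eqref{eq:gal}, and $\widetilde H=H$ along them. On each step $\|u'\|_{(s')}\ls1$. If $p=P$, then $\|y\|_{H^s}\le R+1$.
\end{prop}
\begin{proof}
Lemma \ref{lem:apriori} applies to $u$ and $u'$. Let $\sU$ and $\sU'$ be the propagators for $\kappa_p\sW[\pi u]$ and $\kappa_p\sW[\pi u']$.

\emph{Step 1.} We have $\|P_\sP u(0)\|\le B_0^C\mu+r=o(N_0^{-s})$. As long as the cut-off on the block $\sP$ is not active,
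\[
(i\partial_t+\Delta-\kappa_p\sW)P_\sP u=\kappa_pP_\sP\bigl(F(\pi u)-\sW\pi u\bigr).
\]
Since $\#\sP\le B^{-1}N_0^3$, the right hand side is $O(B^{-\delta}N_0^{-s})$ in $V'$ by \eqref{eq:para}. By \eqref{eq:duh},
\[
\|P_\sP u(t)-\sU(t)P_\sP u(0)\|\ls TB^{-\delta}N_0^{-s}.
\]
So the cut-off on $\sP$ never becomes active. The same holds for $u'$. We project \eqref{eq:bc} onto the cluster of a point $\xi\in\sP_0$, on which both initial data equal $\mu e_\xi+O(r)$. This gives
\[
\|(\sU-\sU')e_\xi\|\ls\mu^{-1}\bigl(r+TB^{-\delta}N_0^{-s}\bigr)\ls TB^{-\delta/2}.
\]
Lemma \ref{lem:probe} and \eqref{eq:scales} now yield
\begin{equation}\label{eq:close}
\|(\sU-\sU')P_{>N_+}\|_{L^2\to L^2}=o(1).
\end{equation}

\emph{Step 2.} For $K>N_+$, let $X_K$ be the maximum of $\|P_{K'}u\|_V+\|P_{K'}u'\|_V$ over all $K'\geq K$ and all steps. By \eqref{eq:grad}, \eqref{eq:para} and \eqref{eq:duh} we have $X_K\ls1$. For $K>C_0N_+$, the same estimates give
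\[
\|P_Ku(t)-\sU(t)P_Kz\|\ls T\bigl(N_+^{4(1-s)}+B^{-\delta}\bigr)X_{K/C_0}\ls N^{-\sigma}X_{K/C_0}
\]
for some $\sigma=\sigma(s,s')>0$, and likewise for $u'$. Here $P_Kz'=\omega P_Kz$, because $P_Kz_0=0$. Hence \eqref{eq:bc} implies
\[
\|(\sU-\omega\sU')P_Kz\|\ls N^{-\sigma}X_{K/C_0}.
\]
By \eqref{eq:close} and $|\omega-1|\geq\frac12$, the left hand side is at least $\frac14\|P_Kz\|$. Using \eqref{eq:duh} once more, we find $X_K\ls N^{-\sigma}X_{K/C_0}$. Iteration shows that
\begin{equation}\label{eq:tail}
\|P_Kz\|\le K^{-3}\qquad\text{for }K\geq C_1N_+,
\end{equation}
where $C_1$ depends only on $\sigma$.

\emph{Step 3.} By \eqref{eq:tail} and \eqref{eq:scales}, the differences $z-z_0$, $z'-z_0$ and $\sR(z-z_0)$ are $o(1)$ in $H^{s'}$. So is $z_0-u_0$, because $mN_*^{s'}\ls N^{-\gamma}$ and $B_0^C\mu N_0^{s'}=o(1)$. Therefore
\[
\|z'-u_0\|_{H^{s'}}=o(1),\qquad\|\sR z-u_0\|_{H^s}\le\eps_0/2+o(1).
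\]
By stability, the solutions of \eqref{eq:nls} with these data are bounded by $R$ in $H^{s'}$ and $H^s$, respectively.

For fixed $N$, \eqref{eq:tail} shows that the data lie in a bounded subset of $H^2$ which does not depend on $\Lambda$. By the local theory, these solutions are bounded in $H^2$ on $[0,T]$, and their Galerkin approximations converge to them in $C([0,T],H^{s'})$, uniformly over the data. So for large $\Lambda$ the solutions of \eqref{eq:gal} are bounded by $R+1$ in the respective norms as long as $\kappa_p=1$. On the next step we use Lemma \ref{lem:five}, and afterwards the evolution is free. If $R_1$ is large in terms of $R$, no cut-off is active along these solutions. Hence they coincide with $u'$ and $u$.
\end{proof}

\section{The action estimate and the proof of the theorems}\label{sect:action}
Let $p=j+\lambda$ and $I=[j\tau_*,(j+1)\tau_*]$. By variation of constants, the family $\Phi_p$ is generated by the Hamiltonian $y\mapsto\int_I\widetilde H(u(t))\,dt$, where $u$ solves \eqref{eq:mod} with $u(T)=y$. The analogous statement holds for $\Psi_p$. For $y\in E$ we define
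\[
\mathcal E(y)=\int_I\bigl(H(u)-H(v)\bigr)dt,
\]
where $u$ and $v$ solve \eqref{eq:gal} and \eqref{eq:pi} with $u(T)=y$ and $v(T)=\Pi y$. By the composition rule for Hamiltonian isotopies and Proposition \ref{prop:reg}, the Hamiltonian $G_p$ of $\chi_p$ satisfies
\begin{equation}\label{eq:G}
G_p(\chi_p(z))=\mathcal E(y)-\mathcal E(y')
\end{equation}
at every eigenpoint.

\begin{prop}\label{prop:action}
At every eigenpoint we have
\[
|G_p(\chi_p(z))|\ls h:=\rho^{8\eta-\delta^2/10}\eps^6N_+^{-2}.
\]
Moreover, $x=\Psi_p^{-1}y'$ satisfies $\|\Pi\sR x-e^{i\vartheta}\varphi\|_{H^1}=o(\eps)$ for some $\vartheta\in\R$.
\end{prop}
\begin{proof}
We join $y'$ to $y$ by the path $y_\alpha=\Psi_p\sR_\alpha x$, $0\le\alpha\le\pi/2$, and estimate $\partial_\alpha\mathcal E(y_\alpha)$. From Step 2 on, $u$ and $v$ denote the solutions in the definition of $\mathcal E(y_\alpha)$, and a dot denotes $\partial_\alpha$.

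\emph{Step 1.} By Proposition \ref{prop:reg} and \eqref{eq:scales}, $\|\Pi y'\|_{H^1}\ls N_-^{1-s'}=o(\eps)$. Small solutions of \eqref{eq:pi} keep their $H^1$-norm up to a factor $2$, by conservation of energy on the intervals where $\kappa_p$ is constant. Hence $\|\Pi x\|_{H^1}=o(\eps)$, and $\langle x,\varphi/m\rangle=o(m)$.

Apply \eqref{eq:para} with $S=\{\xi_*\}$, on which $\sW$ is a real scalar. Along $u'$, and along the solution of \eqref{eq:pi} from $\Pi x$ to $\Pi y'$, the modulus of the coefficient of $e_*$ changes by at most $O(TB^{-\delta}\eps/N_*)=o(m)$. Since $r=o(m)$, we get $|\langle x,e_*\rangle|=m(1+o(1))$. This proves the second assertion. It also shows that $\|\Pi\sR_\alpha x\|_{H^1}\ls\eps$ for all $\alpha$.

\emph{Step 2.} It follows that $\|v\|_{(1)}\ls\eps$ on each step. We claim that on each step
\begin{equation}\label{eq:vdot}
K\|P_K\dot v\|_V\ls\rho^{8\eta}\eps\,d_K,\qquad d_K=\min\Bigl\{\Bigl(\frac KN\Bigr)^{2+\delta},\Bigl(\frac NK\Bigr)^{\delta}\Bigr\}.
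\end{equation}
At time $0$ this follows from \eqref{eq:scales}, because $\dot v(0)$ is a combination of $e_*$ and $\varphi/m$ with coefficients $O(m)$. All frequencies in $\sG$ lie between $N_-$ and $N_+$, so that $K_3^{-1}\ls K_6/K_1$ in Lemma \ref{lem:six}. That lemma therefore gives
\[
\|\Pi P_{K'}F'(v)\Pi P_Kf\|_{V'}\ls\eps^4\min\{K/K',K'/K\}^{1+2\delta}\|f\|_V.
\]
The weight $d_K/K$ varies at most like $K^{\pm(1+\delta)}$, and there are $O(\eps^{-4})$ steps. So \eqref{eq:vdot} follows from Gronwall's inequality.

\emph{Step 3.} From now on we work on $I$, with the envelope $a_K=\max\{K^{1-s'},\eps\}$. We have $\|y_\alpha\|_a\ls1$, hence $\|u\|_a\ls1$ by Lemma \ref{lem:five}. Let
\[
\Omega=3\int|P_{\le B}u|^4\ls1,\qquad\Theta(t)=-\lambda\int_t^{\max I}\Omega,\qquad D=e^{-i\Theta}\dot v.
\]
Then $D$ also satisfies \eqref{eq:vdot}. The functions $e^{i\Theta}\Pi u$ and $v$ agree at the right endpoint of $I$. By \eqref{eq:para} and Lemma \ref{lem:five}, both differ from the same free solution by $O(\eps^4)$ in $\|\cdot\|_a$. Thus
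\begin{equation}\label{eq:uv}
\|\Pi u-e^{-i\Theta}v\|_a\ls\eps^4.
\end{equation}
Let $\|f\|_a\le1$, and let $\Omega'[f]=O(1)$ be the derivative of $\Omega$ with respect to $u$ in the direction $f$. We claim that
\begin{gather}
\int_I\bigl(F(u)-\Omega u-F(e^{-i\Theta}v),D\bigr)dt=O(h),\label{eq:A}\\
\int_I\bigl(F'(u)f-\Omega f-\Omega'[f]u-F'(e^{-i\Theta}v)\Pi f,D\bigr)dt=O(h).\label{eq:B}
\end{gather}

We expand $(F(u),D)$ and $(F'(u)f,D)$ into dyadic pieces, and split each of the five factors other than $D$ by $\Pi$ and $1-\Pi$. Consider first the terms in which four factors are of the form $P_{\le B}(\cdot)$. Recall that the spectrum of $D$ consists of one-point clusters. By Lemma \ref{lem:osc}, these terms add up to those containing $\Omega$ and $\Omega'$, with an error $O(B^{-1}\rho^{8\eta}\eps^2N^{-2})=O(h)$.

In all other terms $K_3>B$. Let $K$ be the frequency of $D$, and put $K_-=\min\{K_6,N\}$ and $K_+=\max\{K_1,N\}$. Distinguishing the cases $K_1\le N$, $K_6\le N\le K_1$ and $N\le K_6$, we find
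\[
K_1^{-2}d_K(K_6/K_1)^\delta\le K_+^{-2}(K_-/K_+)^\delta.
\]
The product of the five envelopes is at most $\eps^5(N/K_-)^{5\eta}$. In Lemma \ref{lem:six}, the summand $K_3^{-4\delta}$ contributes $O(\rho^{8\eta}\eps N^{-2}B^{-\delta})=O(h)$ in total. The other summand contributes at most
\[
\rho^{8\eta}\eps^6\,\theta^\delta K_+^{-2}(K_-/K_+)^{3\delta/4}
\]
for each term. Up to the factor $\rho^{8\eta}\eps^6$, summation gives the following bounds.
\begin{itemize}
\item Terms with $K_6\le N_-$ give $N^{-2}\rho^{-\delta/2}\le N_+^{-2}\rho^{-\delta^2/10}$.
\item Terms with $K_1>N_+$ give $N_+^{-2}(N/N_+)^{\delta/2}\sim N_+^{-2}\rho^{-\delta^2/10}$.
\item The other terms with a factor $(1-\Pi)$ give $N^{-2-\delta/2}$, by \eqref{eq:thin}.
\end{itemize}
All of these are $O(h)$. There remain the terms in which all factors lie in the range of $\Pi$. In these we may replace $\Pi u$ by $e^{-i\Theta}v$, since by \eqref{eq:uv} the error is $O(h+\rho^{8\eta}\eps^{10}N^{-2})=O(h)$. This proves \eqref{eq:A} and \eqref{eq:B}.

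\emph{Step 4.} Let $q=\dot u-D$ and $\|q\|_*=\sum_KK^{-1}a_K\|P_Kq\|_V$. The function $q$ vanishes at the right endpoint of $I$, and
\[
\LL q=\lambda P_{\le\Lambda}\bigl(F'(u)q+F'(u)D-\Omega D-\Pi F'(e^{-i\Theta}v)D\bigr).
\]
The norm $\|y_\alpha\|$ does not depend on $\alpha$, so $(u,\dot u)=0$. This is the purpose of the plane wave $me_*$. It implies
\[
|(u,D)|=|(u,q)|\ls\|q\|_*.
\]
We test the equation for $q$ against $f$ with $\|f\|_a\le1$. By the symmetry of $F'$, Lemma \ref{lem:five} and \eqref{eq:B},
\[
\|q\|_*\ls\Bigl(\inf_K(\tau_*K^3+a_K)+\tau_*\Bigr)\|q\|_*+h.
\]
For small $\tau_*$ and large $N$ we conclude that $\|q\|_*\ls h$. Finally, by \eqref{eq:A} and Lemma \ref{lem:five},
\begin{align*}
\partial_\alpha\mathcal E(y_\alpha)&=\int_I\bigl[(F(u),\dot u)-(F(v),\dot v)\bigr]dt\\
&=\int_I\bigl[(F(u),q)+\Omega\,(u,D)\bigr]dt+O(h)=O(h).
\end{align*}
Integration in $\alpha$ and \eqref{eq:G} complete the proof.
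\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inst}]
Since $P\ls\eps^{-4}$ and $\eta\le\delta^2/200$, we have
\[
Ph\ls\rho^{16\eta-\delta^2/10}r^2=o(r^2).
\]
By Proposition \ref{prop:action} and Lemma \ref{lem:var}, the map $\chi_P$ has an eigenpoint. By \eqref{eq:bc}, $\Pi y=\Psi_P\Pi\sR x$. The second assertion of Proposition \ref{prop:action}, Proposition \ref{prop:wave} and gauge invariance give $\|y\|_{H^s}\geq R+2$. This contradicts Proposition \ref{prop:reg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma$ be the set of $s\in(1,s_0)$ for which some trigonometric polynomial with coefficients in $\mathbb Q+i\mathbb Q$ is $s$-stable. By Theorem \ref{thm:inst}, each polynomial contributes only finitely many points to each compact subinterval of $(1,s_0)$. So $\Sigma$ is countable.

Let $s\in(1,s_0)\setminus\Sigma$ and $R\in\mathbb N$. By the local theory, the set of data whose solution exists for $t\geq0$ and satisfies $\|u(t)\|_{H^s}\le R$ is closed in $H^s$. If it had an interior point, it would contain an $s$-stable polynomial with coefficients in $\mathbb Q+i\mathbb Q$. Hence it is nowhere dense, and the union over $R$ is meagre.
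\end{proof}

\begin{remark}
The argument does not carry over to $\S^3$ or $\S\times\S^2$ as it stands. On $\T^3$, the average of the potential $3|u|^4$ along most geodesics is the single number $\Omega$. On those manifolds it depends on the geodesic, and it defocuses the concentrated wave long before the time $T$.
\end{remark}

\end{document}
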